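\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\und}{\underline}
\newcommand{\wt}{\widetilde}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\Sph}{\mathrm{Sph}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\begin{document}

\title{Fulton--MacPherson compactifications for topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The canonical compactification of the configuration space of a smooth manifold is a manifold with corners, whose strata Sinha identified with spaces of configurations in the tangent bundle. We remove the hypothesis of smoothness. The configuration spaces of a topological manifold have compactifications with the same corners and the same description of strata, unless the manifold has dimension four and nonzero Kirby--Siebenmann invariant, in which case they do not. As a consequence, outside dimension four the canonical compactification depends, as a topological manifold with corners, only on the homeomorphism type of the manifold. We also show that the action of the symmetric group cannot be retained, even for PL manifolds.
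\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The compactifications of Fulton--MacPherson \cite{FM} and Axelrod--Singer \cite{AS} record the directions and relative rates at which points collide, so they appear to need derivatives. We determine exactly which topological manifolds have them. Earlier work is discussed after the definitions and statements.

\subsection{Basic definitions}

\begin{notation}
Throughout, $M$ is a nonempty, second countable topological manifold of dimension $d\geq1$ without boundary. Its tangent microbundle is $\tau M$, and its Kirby--Siebenmann class is $\ks(M)\in H^4(M;\Z/2)$. We write $\und n=\{1,\dots,n\}$. The space of $n$ distinct labelled points in $M$ is $C_n(M)$, and $\wt C_n(\R^d)$ is the quotient of $C_n(\R^d)$ by translations and positive scalings.
\end{notation}

\begin{definition}
A \emph{nest} on a finite set $L$ is a collection $T$ of subsets of $L$, each with at least two elements, any two of which are disjoint or comparable. The \emph{vertices} of $T$ are its members together with an additional \emph{root}. Consider the members of $T$ and the singletons of $L$. The maximal ones are the \emph{children} of the root. Those which are maximal subject to being properly contained in $S\in T$ are the children of $S$, and $c(S)$ is their number.
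\end{definition}

Nests on $\und n$ are the parenthesizations, or equivalently the $f$-trees, of \cite{Sinha}.

\begin{definition}\label{D:completion}
A \emph{completion} of $C_n(M)$ is a metrizable space $X$, with a proper map $p\colon X\to M^n$ and a nest $T(z)$ on $\und n$ for each $z\in X$, satisfying the following.
\begin{enumerate}
\item[(C1)] Each $z$ has a neighborhood homeomorphic to an open subset of $\R^{nd-\#T(z)}\times[0,\infty)^{T(z)}$, in which the nest of a point $(s,(t_S))$ is $\{S: t_S=0\}$.
\item[(C2)] For each nest $T$, the restriction of $p$ to the stratum $X_T=\{z:T(z)=T\}$ is a fiber bundle with fiber $\prod_{S\in T}\wt C_{c(S)}(\R^d)$. Its base is the set of $(x_i)\in M^n$ such that $x_i=x_j$ exactly when $i$ and $j$ lie in the same child of the root.
\end{enumerate}
\end{definition}

Thus $X$ is a topological manifold with corners whose interior $X_\emptyset$ is $C_n(M)$, and $X$ is compact when $M$ is. To describe strata more precisely we need a substitute for the tangent bundle.

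\begin{definition}
A \emph{cone bundle} is a bundle $W$ with fiber $\R^d$ and structure group $\Homeo(S^{d-1})$, acting by radial extension. It has a zero section, a norm, an action of the positive scalars and a unit sphere bundle $SW$. A \emph{cone structure} on a microbundle $\xi$ is a cone bundle $W$ with an isomorphism of microbundles $e\colon W\to\xi$. Two cone structures are \emph{concordant} if they are isomorphic to the two ends of a cone structure on $\xi\times[0,1]$.
\end{definition}

\begin{definition}\label{D:DT}
Let $V$ be a cone bundle over $M$ and $T$ a nest on $\und n$. A point of $D_T(M,V)$ consists of the following data.
\begin{enumerate}
\item Distinct positions in $M$ for the children of the root.
\item For each $S\in T$, distinct positions in $V_x$ for the children of $S$, taken up to a common scaling, with the child containing $\min S$ at $0$. Here $x$ is the position of the child of the root which contains $S$.
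\end{enumerate}
We topologize $D_T(M,V)$ as a bundle over the space of data (1). It maps to $M^n$ by assigning to $i$ the position of the child of the root containing $i$.
\end{definition}

A smooth manifold has a standard cone structure, with $V=TM$, and then $D_T(M,V)$ is the space $D_T(M)$ of \cite{Sinha}. The main theorem of that paper \cite[Theorem 3.8]{Sinha} identifies the strata of the canonical compactification $C_n[M]$ with these spaces. Together with \cite[Theorem 4.4]{Sinha}, it shows that $C_n[M]$ is a completion.

\subsection{Statement of the main theorems}

\begin{theorem}\label{T:main}
Let $M$ be a topological $d$-manifold.
\begin{enumerate}
\item Every cone structure $\theta=(V,e)$ on $\tau M$ gives rise to completions $C_n[M,\theta]$ of $C_n(M)$, for all $n\geq1$, whose strata are homeomorphic over $M^n$ to the spaces $D_T(M,V)$. The maps which forget the last point extend to these completions. If $M$ is smooth and $\theta$ is standard, the choices in the construction can be made so that $C_n[M,\theta]=C_n[M]$.
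\item For each $n\geq2$ the following are equivalent:
\begin{enumerate}
\item $C_n(M)$ has a completion;
\item $\tau M$ has a cone structure;
\item $d\neq4$ or $\ks(M)=0$.
\end{enumerate}
\end{enumerate}
\end{theorem}

By \cite[Theorem 4.7]{Sinha}, $C_n[M]$ depends only on the diffeomorphism type of $M$. Our second theorem is the counterpart for homeomorphisms.

\begin{theorem}\label{T:inv}
Let $f\colon M\to M'$ be a homeomorphism, and let $\theta,\theta'$ be cone structures on $\tau M,\tau M'$. If $d=4$, assume that $f^*\theta'$ is concordant to $\theta$. Whatever choices are made in the construction, there are homeomorphisms $F_n\colon C_n[M,\theta]\to C_n[M',\theta']$ which preserve each stratum and commute with forgetting the last point. Moreover $F_1=f$, and the restriction of $F_n$ to $C_n(M)$ is isotopic to $C_n(f)$.
\end{theorem}

\begin{corollary}\label{C:smooth}
Let $f\colon M\to M'$ be a homeomorphism of smooth $d$-manifolds. If $d=4$, assume that its Casson--Sullivan invariant in $H^3(M;\Z/2)$ vanishes, as it does when $M$ is closed and simply connected. Then for every $n$ there is a homeomorphism $C_n[M]\to C_n[M']$ preserving each stratum.
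\end{corollary}

In the smooth case the symmetric group acts on $C_n[M]$ \cite[Theorem 4.10]{Sinha}. Our construction uses the order of the labels, and the third theorem shows that some such asymmetry is unavoidable.

\begin{theorem}\label{T:sym}
For every $d\geq30$ there is a closed, simply connected PL $d$-manifold $M$ such that, for every $n\geq2$, the transposition of the first two points of $C_n(M)$ does not extend continuously to any completion.
\end{theorem}

\subsection{Review of previous work}

Kupers \cite{Kupers} asked whether the canonical compactification extends to topological manifolds. He showed that for $d\geq 2$ no extension is natural, in that the action of the diffeomorphism group on $C_2[M]$ does not extend to the homeomorphism group. He left the PL case open. Our completions depend on choices, so Theorem~\ref{T:main} is consistent with his result. Theorem~\ref{T:sym} rules out a symmetric PL theory with strata as in (C2), with no assumption of naturality.

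The closest positive result is due to Lin and Xie \cite{LX}. Given a \emph{vector bundle} structure on $\tau M$, they construct compactifications which are stratified topological manifolds, well defined up to concordance. Outside dimension four their hypothesis is equivalent to smoothability of $M$. They measure a cluster of points from its least label, as we do, and they too lose the symmetric group action. Their construction subtracts vectors in the fibers, which cannot be done in a cone bundle.

The dependence of compactified configuration spaces on smooth structures is studied at the level of homotopy types by Arone and Szymik \cite{ArSz}, and in embedding calculus by Knudsen and Kupers \cite{KK}. Chen \cite{Chen} shows that the topology of the two-point compactification, with \emph{both} projections and framing data, determines Kontsevich's characteristic classes. Our $F_2$ is only asserted to commute with the first projection.

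Several of our tools are borrowed. Disc bundles in tangent microbundles of high-dimensional manifolds go back to Stern \cite{Stern}. The freedom to reorder the blow-ups which produce the canonical compactification is known from algebraic geometry \cite{Li}. The microbundles $\tau Y$ of Section~\ref{S:construction} are topological analogues of Melrose's $b$-tangent bundle \cite{Melrose}. To our knowledge the following are new:
\begin{itemize}
\item A construction which uses no linear structure, and so applies to non-smoothable manifolds of dimension at least five.
\item Independence of choices up to homeomorphism, and the resulting topological invariance of $C_n[M]$.
\item The obstructions to existence in dimension four and to symmetry in high dimensions.
\end{itemize}

We leave two questions open. We do not know whether the hypothesis for $d=4$ can be dropped from Corollary~\ref{C:smooth}. Our non-existence results use (C2), and say nothing about compactifications whose strata are only approximate fibrations.

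\section{Cone structures on microbundles}

\subsection{The tangent microbundle}

Put $\Gamma_m=\Top(m)/O(m)$. We use the following facts.
\begin{itemize}
\item $\Gamma_m$ is weakly contractible for $m\leq3$, and $\Homeo(S^3)\simeq O(4)$; see \cite[Essay V, \S5]{KS} and \cite{Hatcher}.
\item The map $\Gamma_m\to\Top/O$ is $(m+1)$-connected for $m\geq4$. For $m\geq5$ this is in \cite[Essay V, \S5]{KS}. For $m=4$ it is \cite[Theorem 8.7A]{FQ}, whose proof was completed in \cite{GGHKP}.
\item The only nonzero homotopy group of $\Top/O$ in degrees at most six is $\pi_3=\Z/2$ \cite{KS}.
\end{itemize}

\begin{proposition}\label{P:cone}
If $d\neq4$, then $\tau M$ has a cone structure, unique up to concordance. If $d=4$, it has one if and only if $\ks(M)=0$. The standard cone structures of two smooth $4$-manifolds correspond up to concordance under a homeomorphism if and only if its Casson--Sullivan invariant vanishes.
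\end{proposition}

\begin{proof}
By the Kister--Mazur theorem \cite{Kister}, concordance classes of cone structures are vertical homotopy classes of lifts of $M\to B\Top(d)$ to $B\Homeo(S^{d-1})$. Let $F$ be the homotopy fiber of $B\Homeo(S^{d-1})\to B\Top(d)$.

The group $O(d)$ is transitive on $S^{d-1}$, and the stabilizer of a point in $\Homeo(S^{d-1})$ is $\Homeo(\R^{d-1})$. Hence $\Homeo(S^{d-1})/O(d)\simeq\Gamma_{d-1}$, and there is a fiber sequence $\Gamma_{d-1}\to\Gamma_d\to F$. Its first map is stabilization. Indeed, the cone on the one-point compactification of $g\in\Top(d-1)$ fixes the ray through the origin of $\R^{d-1}$, and has the form $g\times\mathrm{id}$ near any point of that ray other than the vertex.

By the facts above, $F$ is $d$-connected for $d\neq4$. The cohomology of $M$ with local coefficients vanishes above degree $d$, so obstruction theory gives the first statement.

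For $d=4$, the same facts identify concordance classes of cone structures with classes of lifts to $BO(4)$, and these with classes of lifts of the stable microbundle to $BO$. The only obstruction to such a lift is $\ks(M)$. Two lifts are compared by a single class in $H^3(M;\Z/2)$, which for smooth structures is the Casson--Sullivan invariant (see \cite{Galvin}).
\end{proof}

\subsection{Two lemmas}

Let $B$ be a topological manifold with boundary, and let $B^\circ$ be its interior.

\begin{lemma}\label{L:interior}
For a microbundle $\xi$ over $B$, restriction to $B^\circ$ is a bijection on concordance classes of cone structures.
\end{lemma}

\begin{proof}
A collar \cite{Brown} gives a homotopy $c\colon B\times[0,1]\to B$ with $c_0=\mathrm{id}$, $c_s(B^\circ)\subset B^\circ$ and $c_1(B)\subset B^\circ$. By the homotopy theorem for microbundles \cite[\S3]{Milnor}, identify $c^*\xi$ with $\xi\times[0,1]$, by the identity at time $0$. Then $c_1^*$ takes cone structures and concordances over $B^\circ$ to ones over $B$. It is inverse to restriction, because $c^*\theta$ is a concordance from $\theta$ to $c_1^*\theta$ whether $\theta$ is given over $B$ or over $B^\circ$.
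\end{proof}

\begin{lemma}\label{L:ambient}
Let $W$ be a cone bundle over $B$. Let $(g_s)_{s\in[0,1]}$ be an automorphism of the microbundle $W\times[0,1]$ with $g_0=\mathrm{id}$, and let $\epsilon\colon B\to(0,\infty)$ be continuous. There is a fiberwise isotopy $h_s$ of $W$, with $h_0=\mathrm{id}$ and supported in $\{|w|\leq\epsilon\}$, which agrees with $g_s$ near the zero section.
\end{lemma}

\begin{proof}
Rescale so that $\epsilon=1$. Choose a locally finite partition of unity $\phi_1,\phi_2,\dots$ such that the support of $\phi_i$ has a closed cell $B_i$ as a neighborhood. Trivialize $W$ over $B_i$, and put $\sigma_i=\phi_1+\dots+\phi_i$.

For $(b,a,u)\in B_i\times[0,1]^2$ consider the germ $g_{b,\min(a+u,1)}\circ g_{b,a}^{-1}$. By compactness, these germs are represented on one ball about $0$ by a continuous family of open embeddings into the open unit ball. We apply the isotopy extension theorem with parameters in a cell (\cite{EK}, \cite[\S6]{Sieb}). It shows that on a smaller ball these embeddings agree with a continuous family $K^i_{b,a,u}$ of homeomorphisms supported in the unit ball. Replacing $K^i_{b,a,u}$ by $K^i_{b,a,u}(K^i_{b,a,0})^{-1}$, we may assume $K^i_{b,a,0}=\mathrm{id}$.

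Let $h^i_s$ be $K^i_{b,\,s\sigma_{i-1}(b),\,s\phi_i(b)}$ over $b\in B_i$ and the identity elsewhere. Its germ over $b$ is $g_{b,s\sigma_i(b)}\circ g_{b,s\sigma_{i-1}(b)}^{-1}$. So the locally finite composite $h_s=\cdots\circ h^2_s\circ h^1_s$ has germ $g_s$.
\end{proof}

\section{The construction and its stratification}\label{S:construction}

We begin with two points.

\begin{example}
A cone structure $(V,e)$ identifies a neighborhood of the diagonal in $M^2$ with a neighborhood of the zero section in $V$. Replacing $V$ by $SV\times[0,\infty)$ gives a completion of $C_2(M)$ with boundary $SV$.
\end{example}

For three points the same cone structure cannot simply be used at both $x_1$ and $x_2$. When $x_2$ approaches $x_1$ and the picture is rescaled, the cone at $x_2$ need not converge. Instead we first resolve all collisions with $x_1$. The rescaled neighborhoods of $x_2$ then form a microbundle over the completion of $C_2(M)$, and Lemma~\ref{L:interior} provides a new cone structure on it. We use that to resolve all collisions with $x_2$, and continue.

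\subsection{The auxiliary space $P(N)$}

\begin{definition}
For a finite set $N$, let $P(N)$ be the closure of the image of
\[
(0,\infty)^N\to[0,\infty)^N\times[0,\infty]^{N\times N},\qquad (r_i)\mapsto\big((r_i),(r_i/r_j)\big).
\]
We write $r_i$ and $\rho_{ij}$ for the coordinates of $\rho\in P(N)$. The \emph{flag} $\Fl(\rho)$ is the set of nonempty $A\subset N$ such that $r_i=0$ for all $i\in A$, and $\rho_{ij}=0$ for all $i\in A$, $j\notin A$.
\end{definition}

The space $P(N)$ is contravariant in $N$ and proper over $[0,\infty)^N$. The relation $\rho_{ij}<\infty$ is a total preorder on $N$, and $\Fl(\rho)$ consists of its nonempty initial segments on which $r$ vanishes. So $\Fl(\rho)$ is a chain with union $\{i:r_i=0\}$, and $i,j$ lie in the same members of it exactly when $0<\rho_{ij}<\infty$. Two decompositions follow from the definition.
\begin{enumerate}
\item[(P1)] The part of $P(N)$ where $r_j>0$ for all $j\notin J$ is $P(J)\times(0,\infty)^{N-J}$.
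\item[(P2)] For $i\in N$, the part of $P(N\sqcup\{j\})$ where $0<\rho_{ji}<\infty$ is $P(N)\times(0,\infty)$.
\end{enumerate}

\begin{lemma}\label{L:P}
Let $A_1\supsetneq\dots\supsetneq A_m\supsetneq A_{m+1}=\emptyset$ be subsets of $N$. The points with flag $\{A_1,\dots,A_m\}$ lie in an open subset of $P(N)$ homeomorphic to $[0,\infty)^m\times(0,\infty)^{\#N-m}$, in which the flag of $(t,s)$ is $\{A_b:t_b=0\}$. They form a copy of
\[
(0,\infty)^{N-A_1}\times\prod_{b=1}^m\big((0,\infty)^{A_b-A_{b+1}}/\text{scaling}\big).
\]
\end{lemma}

\begin{proof}
Choose $i_b\in A_b-A_{b+1}$. Put $t_1=r_{i_1}$, and $t_b=\rho_{i_bi_{b-1}}$ for $b>1$. As the coordinates $s$ take $r_j$ for $j\notin A_1$, and $\rho_{ji_b}$ for $j\in A_b-A_{b+1}$ with $j\neq i_b$. Consider the open set on which $t$ is finite and $s$ is finite and nonzero. On $(0,\infty)^N$, each $r_i$ and one of each pair $\rho_{ij},\rho_{ji}$ is a monomial in $(t,s)$ with no negative power of any $t_b$. These monomials define a continuous inverse to $(t,s)$, and the remaining assertions can be read from them.
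\end{proof}

\subsection{Systems and their blow-ups}

Spaces in this subsection are locally compact, Hausdorff and second countable. Let $Y$ be a contravariant functor from finite sets to spaces. We write $y|_K$ for restriction to a subset $K$, and abbreviate $Y(\und 1),Y(\und 2)$ to $Y(1),Y(2)$. We write $y|_{ij}\in Y(2)$ for the pullback along $1\mapsto i$, $2\mapsto j$. The \emph{diagonal} $\Delta\subset Y(2)$ is the image of $Y(1)$. It is a retract, and so is closed.

\begin{definition}
A \emph{system} is such a functor $Y$, together with an open neighborhood $O$ of $\Delta$, satisfying the following.
\begin{enumerate}
\item[(S1)] The diagonal and the first restriction make $Y(1)\to Y(2)\to Y(1)$ a $d$-dimensional microbundle, which we call $\tau Y$.
\item[(S2)] For $i\in N$, the map $y\mapsto(y|_N,y|_{ij})$ is a homeomorphism
\[
\{y\in Y(N\sqcup\{j\}):y|_{ij}\in O\}\to Y(N)\times_{Y(\{i\})}O.
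\]
\end{enumerate}
\end{definition}

The basic example is $Y(N)=M^N$ with $O=M^2$, for which $\tau Y=\tau M$.

Let $(W,e)$ be a cone structure on $\tau Y$. Choose a continuous function $r\colon Y(2)\to[0,\infty)$ which vanishes exactly on $\Delta$ and equals $|e^{-1}|$ near it. Choose an open neighborhood $O_e\subset O$ of $\Delta$ on which $r=|e^{-1}|$, and regard $O_e$ as a subset of $W$. Let $\widehat Y\to Y(2)$ be the proper map obtained by replacing $O_e$ with its preimage under $SW\times[0,\infty)\to W$. We write $*N$ for $\{*\}\sqcup N$.

\begin{definition}
The \emph{blow-up} of $Y$ along $(W,e)$ is the functor
\[
Y'(N)\subset Y(*N)\times\widehat Y^N\times P(N)
\]
consisting of those $(y,(\hat y_j),\rho)$ such that, for all $j\in N$, the point $\hat y_j$ lies over $y|_{*j}$ and $r_j=r(y|_{*j})$. Let $O'\subset Y'(2)$ be the set where $y|_{12}\in O$ and $0<\rho_{21}<\infty$.
\end{definition}

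The projection $Y'(N)\to Y(*N)$ is proper, and it is a homeomorphism over the set where no $y|_{*j}$ lies in $\Delta$. Note that $Y'(\emptyset)=Y(1)$ and $Y'(1)=\widehat Y$. Two choices of $r$ differ by a positive continuous factor, and $(0,\infty)^N$ acts on $P(N)$ preserving flags. Hence, up to canonical isomorphism preserving flags, $Y'$ depends only on the functor $N\mapsto Y(*N)$ and the germ of $e$.

\begin{lemma}\label{L:local}
For $J\subset N$, let $\mathcal U_J\subset Y'(N)$ be the open set where $y|_{*j}\in O_e$ for $j\in J$ and $y|_{*j}\notin\Delta$ for $j\notin J$. These sets cover $Y'(N)$. The set $\mathcal U_J$ is homeomorphic to the space of triples
\[
y_0\in Y(*(N-J)),\qquad (u_j)\in(SW_{y_0|_*})^J,\qquad \rho\in P(J),
\]
subject to the open conditions $r_ju_j\in O_e$ for $j\in J$ and $y_0|_{*j}\notin\Delta$ for $j\notin J$.
\end{lemma}

\begin{proof}
A point lies in $\mathcal U_J$ for $J=\{j:r_j=0\}$. Apply (S2) once for each $j\in J$. It shows that on $\mathcal U_J$ the coordinate $y$ is equivalent to its restriction $y_0$ together with the vectors $y|_{*j}\in O_e$, $j\in J$. A lift $\hat y_j$ of such a vector is an expression of it as $r_ju_j$. For $j\notin J$ the lift is unique. Finally (P1) replaces $P(N)$ by $P(J)$.
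\end{proof}

\begin{proposition}
The blow-up $(Y',O')$ is a system.
\end{proposition}

\begin{proof}
For (S2), take a point of $Y'(N)$ and a point of $O'\subset Y'(\{i,j\})$ which agree on $\{i\}$. By (S2) for $Y$, there is a unique $y\in Y(*N\sqcup\{j\})$ with the given restrictions to $*N$ and to $\{i,j\}$. Its restriction to $\{*,i,j\}$ is also the given one, by (S2) again. The $\hat y_l$ are all given, and (P2) determines $\rho$. This defines a continuous inverse to the map in (S2).

Condition (S1) is local near a point $z\in Y'(1)$ and its image in the diagonal. If $r_1(z)>0$, then near these points $Y'(2)\to Y'(1)$ is $Y(*\und2)\to Y(*\und1)$. By (S2), this is a pullback of $\tau Y$.

If $r_1(z)=0$, apply Lemma~\ref{L:local} with $J=N$, and trivialize $W$ locally. Then $Y'(1)$ has coordinates $(y_0,u_1,r_1)$. By (P2), $Y'(2)$ has the further coordinates $u_2\in S^{d-1}$ and $\rho_{21}\in(0,\infty)$. The vector $\rho_{21}u_2-u_1\in\R^d$ is a fiber coordinate which vanishes exactly on the diagonal.
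\end{proof}

\subsection{Stratification of towers}

Fix a cone bundle $V$ over $M$.

\begin{definition}
A \emph{tower} is a finite or infinite sequence of systems $(Y_k,O_k)$ obtained as follows. We start with $Y_0(N)=M^N$ and $O_0=M^2$. The system $Y_k$ is a blow-up of $Y_{k-1}$, with the label $*$ renamed $k$. The projections $Y_k(N)\to Y_{k-1}(kN)\to\cdots$ compose to a proper map
\[
p=(p_l)\colon Y_k(N)\to M^L,\qquad L=\und k\sqcup N.
\]
We require the cone structure $e_k$ used to form $Y_k$ to have cone bundle $p_k^*V$ over $Y_{k-1}(\{k\})$.
\end{definition}

For each $a\leq k$, a point $y\in Y_k(N)$ has a coordinate $\rho^a\in P(L-\und a)$ coming from the $a$th blow-up. Define
\[
T(y)=\{\{a\}\cup A: a\leq k,\ A\in\Fl(\rho^a)\}.
\]

\begin{lemma}\label{L:twin}
Let $i\in N$ and $y\in Y_k(N\sqcup\{j\})$, with $y|_{ij}\in O_k$. Then $T(y)$ is obtained from $T(y|_N)$ by adjoining $j$ to every member which contains $i$.
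\end{lemma}

\begin{proof}
The recursive definition of $O_k$ gives $0<\rho^a_{ji}<\infty$ for every $a\leq k$. So $i$ and $j$ are equivalent in each of the preorders which define the flags.
\end{proof}

In $Y_k(N)$, collisions among the points labelled by $N$ are not yet resolved. We extend Definition~\ref{D:DT} accordingly. Order $L$ with $\und k$ first. Call a subset of $L$ \emph{$k$-marked} if it meets $\und k$, and call a nest $k$-marked if all its members are. For a $k$-marked nest $T$, define $D^k_T$ in the same way as $D_T(M,V)$, except that two children of a vertex may have the same position if neither is $k$-marked.

\begin{theorem}\label{T:tower}
In any tower the following hold for all $k$ and $N$.
\begin{enumerate}
\item Each $T(y)$ is a $k$-marked nest, and $Y_k(N)$ has charts as in \textup{(C1)}, of dimension $d\cdot\#L$.
\item For each $k$-marked nest $T$, the stratum $\{y:T(y)=T\}$ is homeomorphic over $M^L$ to $D^k_T$.
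\item Under this homeomorphism, for distinct $i,j\in N$, we have $y|_{ij}\in\Delta$ if and only if $\{i\}$ and $\{j\}$ are children of the same vertex with the same position.
\end{enumerate}
\end{theorem}

\begin{proof}
For $k=0$ the only $k$-marked nest is empty, and $D^0_\emptyset=M^N$. Assume the theorem for $k-1$ and all finite sets.

Consider a point $(y_0,(u_j),\rho)$ of $\mathcal U_J\subset Y_k(N)$. By Lemma~\ref{L:twin}, applied in $Y_{k-1}$ with $i=k$, its collection of subsets is
\begin{equation}\label{E:nest}
\{S\cup J: k\in S\in T(y_0)\}\ \cup\ \{S:k\notin S\in T(y_0)\}\ \cup\ \{\{k\}\cup A:A\in\Fl(\rho)\}.
\end{equation}
This is a $k$-marked nest. The sets of the third kind are distinct from the others, since they miss $\und{k-1}$. To prove (1), take the product of a chart at $y_0$, charts in the sphere factors and a chart from Lemma~\ref{L:P}.

Now let $T$ be a $k$-marked nest. Its members with least element $k$ form a chain
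\[
\{k\}\cup J_1\supsetneq\dots\supsetneq\{k\}\cup J_m,\qquad m\geq0.
\]
Put $J_{m+1}=\emptyset$ and $J=J_1$. Every other member of $T$ meets $\und{k-1}$, so it either contains $\{k\}\cup J$ or is disjoint from it. Deleting $J$ from these other members gives a $(k-1)$-marked nest $T_0$ on $L-J$. By \eqref{E:nest}, the stratum of $T$ consists of the triples $(y_0,(u_j),\rho)\in\mathcal U_J$ with
\[
T(y_0)=T_0,\qquad y_0|_{kj}\notin\Delta\ \text{ for } j\in N-J,\qquad \Fl(\rho)=\{J_1,\dots,J_m\}.
\]
The conditions $r_ju_j\in O_{e_k}$ hold automatically, as $r_j=0$ for $j\in J$.

By (2) and (3) for $k-1$, such a $y_0$ is a point of $D^{k-1}_{T_0}$ in which $\{k\}$ shares its position with no other child of its parent. Rename this child $\{k\}\cup J$. Then $y_0$ supplies exactly the data which $D^k_T$ requires at the root and at the vertices outside the chain.

By Lemma~\ref{L:P}, the pair $((u_j),\rho)$ amounts to a family of nonzero vectors in $V_{p_k(y_0)}$ indexed by $J_b-J_{b+1}$, taken up to scaling, for each $b$. These are exactly the data required at the vertex $\{k\}\cup J_b$. Indeed, its children are the marked set $\{k\}\cup J_{b+1}$, placed at $0$, and the unmarked singletons of $J_b-J_{b+1}$. Since $p_j=p_k$ on this stratum for $j\in J$, the identification is over $M^L$. This proves (2).

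For (3), let $y'\in Y_k(N)$ lie over $y\in Y_{k-1}(kN)$. By (S2), $y'|_{ij}$ is diagonal if and only if $y|_{ij}$ is diagonal, $\hat y_i=\hat y_j$ and $\rho_{ij}=1$. If $i,j\notin J$, the first condition implies the others, and (3) follows from the same statement for $y_0$. If $i,j\in J$, the first condition is automatic by (S2). The other two then say that $i$ and $j$ lie in the same $J_b-J_{b+1}$ and have equal vectors. If just one of $i,j$ lies in $J$, then $\rho_{ij}\in\{0,\infty\}$, and the two singletons have different parents.
\end{proof}

\subsection{Construction of the completions}

By Theorem~\ref{T:tower}, $Y_k(N)$ is a topological manifold with boundary. Its interior is the stratum of the empty nest, which $p$ identifies with
\[
U_k(N)=\{(x_l)\in M^L: x_a\neq x_l\text{ whenever } a\in\und k\text{ and } l\neq a\}.
\]
In particular the interior of $Y_{k-1}(\{k\})$ is $C_k(M)$, and over this interior $\tau Y_{k-1}$ is canonically $p_k^*\tau M$.

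\begin{definition}
Let $\theta=(V,e)$ be a cone structure on $\tau M$. A \emph{$\theta$-tower} is an infinite tower in which the restriction of each $e_k$ to $C_k(M)$ is concordant to $p_k^*\theta$. Given one, set
\[
C_n[M,\theta]=Y_n(\emptyset)=Y_{n-1}(\{n\}).
\]
\end{definition}

\begin{proposition}\label{P:exist}
Every cone structure $\theta$ on $\tau M$ has a $\theta$-tower. The resulting spaces $C_n[M,\theta]$ are completions with strata $D_T(M,V)$, and the maps forgetting the last point extend to them.
\end{proposition}

\begin{proof}
Suppose the tower has been built through $Y_{k-1}$. Lemma~\ref{L:interior} gives a cone structure on $\tau Y_{k-1}$ whose restriction to $C_k(M)$ is concordant to $p_k^*\theta$. Its cone bundle is isomorphic to $p_k^*V$ over the interior. It is therefore isomorphic to $p_k^*V$ everywhere, since the inclusion of the interior is a homotopy equivalence. Use it to form $Y_k$.

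Theorem~\ref{T:tower} with $N=\emptyset$ gives (C1) and identifies the strata with the $D_T(M,V)$, which implies (C2). The forgetful map is the restriction $Y_{n-1}(\{n\})\to Y_{n-1}(\emptyset)$.
\end{proof}

\section{First properties}

\subsection{Comparison with the canonical compactification}

Let $M\subset\R^m$ be a smooth submanifold. Recall from \cite{Sinha} that $C_n[M]$ is the closure of $C_n(M)$ with respect to the coordinates
\[
x_i\in M,\qquad \pi_{ij}=\frac{x_i-x_j}{|x_i-x_j|}\in S^{m-1},\qquad s_{ijl}=\frac{|x_i-x_j|}{|x_i-x_l|}\in[0,\infty].
\]

For $y$ near $x$, let $\log_xy\in T_xM$ be the vector of length $|y-x|$ in the direction of the orthogonal projection of $y-x$. Near $x$, the manifold is a graph of small slope over $T_xM$. So for a suitable continuous $\varepsilon\colon M\to(0,\infty)$, the map $\log$ is a homeomorphism from $\{(x,y):|y-x|<\varepsilon(x)\}$ onto the open $\varepsilon$-disc bundle of $TM$. Moreover
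\begin{equation}\label{E:log}
\log_xy=(y-x)+o(|y-x|),\quad\text{locally uniformly in }x.
\end{equation}
The inverse of $\log$ is the standard cone structure $\theta_M$. A radial isotopy carries $\log$ to the orthogonal projection, so $\theta_M$ represents the usual vector bundle structure on $\tau M$.

\begin{theorem}\label{T:compare}
There is a $\theta_M$-tower for which the identity of $C_n(M)$ extends to a homeomorphism $C_n[M,\theta_M]\to C_n[M]$ preserving each stratum, for every $n$.
\end{theorem}

\begin{proof}
All the spaces involved are metrizable. So a map defined on a dense subset extends continuously provided it carries those sequences which converge in the whole space to convergent sequences.

Say that a sequence of nonzero vectors \emph{converges up to scale} if the corresponding unit vectors converge. Call a sequence in $U_k(N)$ \emph{$k$-convergent} if it converges in $M^L$ and all $\pi_{aj}$ and $s_{ajl}$ with $a\leq k$ and $j,l\in L-\und a$ converge. The second condition is equivalent to convergence up to scale of $(x_j-x_a)_{j\in K}$, for all $a\leq k$ and all nonempty $K\subset L-\und a$.

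We build a tower in which a sequence in $U_k(N)$ converges in $Y_k(N)$ exactly when it is $k$-convergent. This holds for $k=0$. Assume it for $k-1$, and put
\[
\delta=\tfrac14\min\big(\varepsilon(x_k),|x_k-x_1|,\dots,|x_k-x_{k-1}|\big),\qquad \ell_j=|x_j-x_k|/\delta.
\]
When $\ell_j<2$, put $v_j=\delta^{-1}\log_{x_k}x_j$, so that $|v_j|=\ell_j$.

\smallskip\noindent\emph{Step 1. Along a $(k-1)$-convergent sequence in $U_{k-1}(kN)$, the ratios $\delta/|x_k-x_b|$ converge for $b<k$, and $(\delta,(x_j-x_k)_{j\in K})$ converges up to scale for every $K\subset N$.}

This is clear if $\lim\delta>0$, so suppose $\delta\to0$. For $a<b<k$, the pair $(x_k-x_a,x_k-x_b)$ is an invertible linear function of $(x_b-x_a,x_k-x_a)$, so it converges up to scale. Hence all ratios among the distances $|x_k-x_b|$ converge in $[0,\infty]$, and for some $a<k$ we have $|x_k-x_a|/\delta\to4$. This gives the first claim. The tuple $(x_k-x_a,(x_j-x_k)_{j\in K})$ is an invertible linear function of $(x_j-x_a)_{j\in\{k\}\cup K}$, which gives the second.

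\smallskip\noindent\emph{Step 2. The cone structure $e_k$.}

Take $N=\{j\}$. By Step 1, $\ell_j$ extends to a continuous map $Y_{k-1}(\{k,j\})\to[0,\infty]$. Along a convergent sequence with $\lim\ell_j<2$, the vector $v_j$ converges. This is clear if $\lim\delta>0$, and otherwise it follows from Step 1 and \eqref{E:log}.

Conversely, suppose that $(x_1,\dots,x_k)$ is $(k-1)$-convergent and that $v_j$ converges to a vector of length less than $2$. Then $x_j$ converges in $M$. The vector $(x_j-x_k)/\delta$ also converges, by \eqref{E:log} if $\delta\to0$. For $b<k$,
\[
\frac{x_j-x_b}{|x_k-x_b|}=\frac{x_k-x_b}{|x_k-x_b|}+\frac{\delta}{|x_k-x_b|}\cdot\frac{x_j-x_k}{\delta}
\]
converges to a vector of length between $1/2$ and $3/2$. So $\pi_{bj}$ converges, $s_{bjk}$ converges in $(0,\infty)$, and $s_{bjl}=s_{bjk}s_{bkl}$ converges. The sequence $(x_1,\dots,x_k,x_j)$ is therefore $(k-1)$-convergent.

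It follows that $v_j$ extends to a homeomorphism, over $Y_{k-1}(\{k\})$, from $\{\ell_j<2\}$ to the open disc bundle of radius $2$ in $p_k^*TM$. By density it takes the diagonal to the zero section. Let $e_k$ be its inverse. Over $C_k(M)$ this is $p_k^*\theta_M$ rescaled by the positive function $\delta$, so it is concordant to $p_k^*\theta_M$. Form $Y_k$ using $e_k$ and $r=\min(1,\ell_j)$.

\smallskip\noindent\emph{Step 3. Convergence in $Y_k(N)$.}

Take a sequence in $U_k(N)$ which converges in $Y_{k-1}(kN)$, and let $J=\{j:\ell_j\to0\}$. It converges in $Y_k(N)$ if and only if $v_j/|v_j|$ and $\ell_j/\ell_l$ converge for all $j,l\in J$. By \eqref{E:log}, this says that $\pi_{kj}$ and $s_{kjl}$ converge for $j,l\in J$. If $l\notin J$, then $\delta/|x_l-x_k|$ is bounded, and Step 1 shows that $\pi_{kl}$, $s_{kjl}$ and $s_{klj}$ converge automatically. This completes the induction.

\smallskip
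Now take $k=n$ and $N=\emptyset$. Along an $n$-convergent sequence, $(x_j-x_a,x_l-x_a)$ converges up to scale for $a<j<l$. So the triple of side lengths of each triangle converges up to scale, and at most one side has limit zero. Hence all the coordinates $\pi_{ij}$ and $s_{ijl}$ converge. The same sequences therefore converge in $C_n[M,\theta_M]$ and in $C_n[M]$, which identifies the two spaces.

By our choice of $r$, a set $S$ with least element $a$ belongs to the nest of a limit point exactly when $|x_j-x_a|\to0$ and $s_{ajl}\to0$ for all $j\in S-\{a\}$ and $l\notin S$. This is the stratification of \cite[Section 3.1]{Sinha}.
\end{proof}

Proposition~\ref{P:exist} and Theorem~\ref{T:compare} prove Theorem~\ref{T:main}(1).

\subsection{Independence of choices and topological invariance}

\begin{proof}[Proof of Theorem~\ref{T:inv}]
Identify $M'$ with $M$ through $f$. Then $\theta$ and $\theta'$ are concordant, by hypothesis or by Proposition~\ref{P:cone}. Let $(Y_k,e_k)$ be a $\theta$-tower and $(\bar Y_k,\bar e_k)$ a $\theta'$-tower. We construct isomorphisms of functors $\Phi_k\colon Y_k\to\bar Y_k$ with two properties:
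\begin{enumerate}
\item[(i)] $\Phi_k$ preserves nests;
\item[(ii)] the restriction of $\Phi_k$ to interiors is isotopic to the identity through automorphisms of the functor $U_k$.
\end{enumerate}
Let $\Phi_0$ be the identity, and suppose $\Phi_{k-1}$ is given.

Pull $\bar e_k$ back by $\Phi_{k-1}$ to a cone structure on $\tau Y_{k-1}$. Over $C_k(M)$, the isotopy in (ii) gives a concordance from this structure to $\bar e_k$. There $\bar e_k$ is concordant to $p_k^*\theta'$, hence to $p_k^*\theta$, hence to $e_k$. By Lemma~\ref{L:interior}, $\Phi_{k-1}^*\bar e_k$ and $e_k$ are concordant over all of $Y_{k-1}(1)$.

The cone bundle of a concordance is a product with $[0,1]$, so the concordance is an isotopy of microbundle isomorphisms starting at $e_k$. Apply Lemma~\ref{L:ambient} with small $\epsilon$, and transport the result by $e_k$. We obtain an isotopy $h_s$ of $Y_{k-1}(2)$ over the first restriction. It fixes $\Delta$, and is supported in a closed subset of $Y_{k-1}(2)$ contained in $O_{k-1}$. The map $\Phi_{k-1}h_1$ carries the germ of $e_k$ to that of $\bar e_k$, up to an isomorphism of cone bundles.

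For $j\in N$, define an isotopy of $Y_{k-1}(kN)$ as follows. By (S2), the open set where $y|_{kj}\in O_{k-1}$ is
\[
Y_{k-1}(k(N-\{j\}))\times_{Y_{k-1}(\{k\})}O_{k-1}.
\]
Use $\mathrm{id}\times h_s$ there and the identity elsewhere. This preserves nests by Lemma~\ref{L:twin}. Let $H_s$ be the composite of these isotopies over all $j\in N$.

On the interior, $H_s$ fixes $x_1,\dots,x_k$. To every $x_j$ it applies one and the same homeomorphism of $M$, which depends only on $(s,x_1,\dots,x_k)$. Since interiors are dense, $H_s$ is independent of the order of composition and natural in $N$.

Thus $\Phi_{k-1}H_1$ is an isomorphism from $N\mapsto Y_{k-1}(kN)$ to $N\mapsto\bar Y_{k-1}(kN)$ which preserves nests and matches the cone structures. It induces an isomorphism $\Phi_k$ of blow-ups. This preserves flags, and so satisfies (i). For (ii), compose $H_s$ with the isotopy given for $\Phi_{k-1}$. Both preserve the conditions $x_j=x_k$, so the composite restricts to $U_k(N)$.

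On $Y_k(\emptyset)=Y_{k-1}(\{k\})$ we have $\Phi_k=\Phi_{k-1}$. Let $F_n$ be $\Phi_n$ on $Y_n(\emptyset)$. These maps commute with forgetting the last point, by naturality of $\Phi_{n-1}$.
\end{proof}

Corollary~\ref{C:smooth} follows from Theorems~\ref{T:inv} and~\ref{T:compare} and Proposition~\ref{P:cone}.

\section{Obstructions to existence and to symmetry}

Let $X$ be any completion of $C_n(M)$, with $n\geq2$. Let $\Omega\subset M^n$ be the open set of tuples with no coincidence except possibly $x_1=x_2$. Let $D\cong C_{n-1}(M)$ be the part of $\Omega$ where $x_1=x_2$.

By (C1) and (C2), $p^{-1}(\Omega)$ is a manifold with boundary, and its boundary $Z$ is an $S^{d-1}$-bundle over $D$. The map $p^{-1}(\Omega)\to\Omega$ is a proper surjection, hence a quotient map, and it is injective away from $Z=p^{-1}(D)$. So an open collar of $Z$ maps onto a neighborhood of $D$ in $\Omega$ which is a cone bundle $W$ with $SW=Z$.

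We will use Milnor's theorem that if a submanifold $A\subset B$ has a normal microbundle $W$, then $\tau B|_A\cong\tau A\oplus W$ \cite[Theorem 5.9]{Milnor}.

\subsection{Dimension four}

\begin{proof}[Proof of Theorem~\ref{T:main}(2)]
Conditions (b) and (c) are equivalent by Proposition~\ref{P:cone}, and they imply (a) by Proposition~\ref{P:exist}. Suppose that (a) holds and $d=4$. We have
\[
\tau D\oplus p_1^*\tau M\cong\tau\Omega|_D\cong\tau D\oplus W.
\]
Since $\Homeo(S^3)\simeq O(4)$, the bundle $W$ comes from a vector bundle. Hence $p_1^*\ks(M)=0$ in $H^4(C_{n-1}(M);\Z/2)$.

Suppose that $\ks(M)\neq0$. Then it is nonzero on some component $M_0$, which must be closed. By duality, the kernel of
\[
H^4(M_0^{n-1};\Z/2)\to H^4(C_{n-1}(M_0);\Z/2)
\]
is spanned by the duals of the diagonals $\{x_i=x_j\}$. Let $z$ be the sum of the fundamental classes of the $n-1$ coordinate copies of $M_0$ through a point of $C_{n-1}(M_0)$. Each diagonal meets exactly two of these copies, once each and transversely, so its dual vanishes on $z$. But $p_1^*\ks(M_0)$ takes the value $1$ on $z$. So it is not in the kernel, a contradiction.
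\end{proof}

\subsection{The symmetric group}

Let $\Sph(B)=[B,\Z\times BG]$ be the group of virtual spherical fibrations under fiberwise join. A microbundle has a class in this group, additively for Whitney sum. As $\Sph$ is the degree zero part of a cohomology theory, it is a module over stable cohomotopy $\pi^0$.

A finite covering of a space $R$ has a class $\lambda\in\pi^0(R)$, the transfer of $1$. We use the standard description of transfers in terms of the infinite loop structure (\cite{KP}, \cite[Chapter 4]{Adams}). It says that for a spherical fibration $\zeta$ over $B$, the product $\zeta\times\lambda\in\Sph(B\times R)$ is the fibration whose fiber over $(b,r)$ is the join of copies of $\zeta_b$, one for each point over $r$.

For $\gamma\in H^1(R;\Z/2)$, let $R_\gamma$ be the corresponding double covering and $\lambda_\gamma$ its class. From now on $R=\R P^2\times S^1$, and $\alpha,\beta$ are the generators of $H^1$ coming from the two factors. Put
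\[
\Theta=\lambda_\alpha\lambda_\beta+2-\lambda_\alpha-\lambda_\beta-\lambda_{\alpha+\beta}\in\pi^0(R).
\]
This comes from the classical Brauer relation among the permutation representations of $(\Z/2)^2$.

\begin{proposition}\label{P:brauer}
If the transposition of the first two points extends continuously to $X$, then the class $\xi$ of $p_1^*\tau M$ satisfies $\xi\times\Theta=0$ in $\Sph(D\times R)$.
\end{proposition}

\begin{proof}
By density, the extension $\iota$ is an involution covering the transposition of $M^n$. So it preserves each fiber of $Z\to D$.

We claim that $\iota$ has no fixed point in $Z$. A fixed point would have arbitrarily small invariant neighborhoods, and also arbitrarily small half-ball neighborhoods. For any $m$ we could then find invariant neighborhoods $A_0\subset\dots\subset A_m$ such that each inclusion $A_i-Z\to A_{i+1}-Z$ is null-homotopic. Extending over one hemisphere at a time gives an equivariant map from $S^m$, with the antipodal action, to $C_n(M)$. For $m>nd$ this is impossible, since the $m$th power of the class of the covering $C_n(M)\to C_n(M)/\iota$ vanishes.

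Hence $p^{-1}(\Omega)/\iota$ is a manifold with boundary. Lifting a collar from it, we may assume that $W$ is an invariant neighborhood of $D$, on which the transposition is the radial extension of $\iota|_Z$.

For $\gamma\in H^1(R;\Z/2)$, put $W_\gamma=W\times_{\Z/2}R_\gamma$. This is a normal bundle for $D\times R$ in the manifold $E=\Omega\times_{\Z/2}R_\gamma$. The splitting of $\tau(\Omega\times R_\gamma)$ by factors is equivariant, with the first two summands interchanged. Let $\omega$ be the class of $\tau R\oplus\bigoplus_{i\geq3}p_i^*\tau M$. Then $\tau E|_{D\times R}$ has class $\xi\times\lambda_\gamma+\omega$, while $\tau(D\times R)$ has class $\xi\times1+\omega$. By Milnor's theorem,
\begin{equation}\label{E:W}
[W_\gamma]=\xi\times(\lambda_\gamma-1).
\end{equation}

Now regard $W_\alpha$ as a bundle over $D\times\R P^2$. It carries the fiberwise involution $\iota$. On the sphere bundle $Z'=SW_\alpha*SW_\alpha$ of $W_\alpha\oplus W_\alpha$, define $g(v,w)=(\iota w,v)$. Then $g^2(v,w)=(\iota v,\iota w)$, so neither $g^2$ nor $g$ has a fixed point.

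A fiberwise self-map of $Z'$ without fixed points is a section of the bundle over $Z'$ whose fiber at $z$ is the sphere containing $z$, with $z$ removed. These fibers are Euclidean spaces, so any two such maps are fiber homotopic. Thus $g\simeq g^2$, and so $g\simeq\mathrm{id}$.

It follows that the interchange $g\circ(\mathrm{id}\oplus\iota)$ of the two summands is fiber homotopic to $\mathrm{id}\oplus\iota$. The mapping tori of these two maps are then equivalent spherical fibrations over $D\times\R P^2\times S^1$. That is,
\[
[W_\alpha]\cdot\lambda_\beta=[W_\alpha]+[W_{\alpha+\beta}].
\]
Substituting \eqref{E:W} gives $\xi\times\Theta=0$.
\end{proof}

\begin{lemma}\label{L:theta}
Let $q\colon R\to S^3$ be the collapse onto the top cell, and let $\nu\in\pi^s_3=\Z/24$ be the Hopf class. Then $\Theta=q^*\nu$.
\end{lemma}

\begin{proof}
The class $\Theta$ vanishes on $\R P^2\vee S^1$. So it lies in the summand $\wt\pi^0(\R P^2\wedge S^1)$, where $\R P^2\wedge S^1=S^2\cup_2e^3$. The unit $\pi^0\to KO^0$ sends $\lambda_\gamma$ to $1+L_\gamma$, with $L_\gamma$ the line bundle of $\gamma$. It therefore sends $\Theta$ to $L_\alpha L_\beta-L_{\alpha+\beta}=0$. Since $\pi_2^s\to\pi_2KO$ is injective, $\Theta$ vanishes on $S^2$. Hence $\Theta$ lies in $q^*\pi_3^s\cong\pi^s_3/2=\Z/2$, and it suffices to show that $\Theta\neq0$.

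Let $K=(\Z/2)^2$. Then $\Theta$ is the difference of the classes of the six-sheeted coverings of $R$ associated with two $K$-sets. The first, $E_1$, is a free orbit together with two fixed points. The second, $E_2$, is the union of the three orbits of size two.

If $\Theta=0$, the two classifying maps $R\to B\Sigma_6$ become homotopic in $QS^0$. The map $H^*(QS^0;\Z/2)\to H^*(B\Sigma_6;\Z/2)$ is onto \cite{BP,Nakaoka}. So the two maps would agree on mod $2$ cohomology.

Let $c\in H^3(B\Sigma_6;\Z/2)$ be the transfer from $\Sigma_4\times\Sigma_2$ of the class $w_3$ of the permutation representation of $\Sigma_4$. Transfers to $K$ from proper subgroups vanish mod $2$. By the double coset formula, $c(E_i)$ is therefore the sum of the $w_3(\R^A)$ over the invariant four-element subsets $A\subset E_i$. For $E_2$, each $\R^A$ is a sum of two lines and a trivial plane, so $c(E_2)=0$. For $E_1$, the only such subset is the free orbit, so $c(E_1)=\alpha\beta(\alpha+\beta)$. On $R$ this is $\alpha^2\beta\neq0$.
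\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sym}]
We use Toda's calculations \cite{Toda}. The group $\pi^s_{14}=(\Z/2)^2$ is generated by $\sigma^2$ and $\kappa$. We have $\sigma\nu=0$, and $\kappa\nu$ is nonzero in $\pi^s_{17}=(\Z/2)^4$.

In the exact sequence
\[
\pi_{15}(B\Top)\to\pi_{15}(BG)=\pi^s_{14}\to\pi_{14}(G/\Top)=\Z/2,
\]
the second map is the Kervaire invariant, which is nonzero on $\sigma^2$ (see \cite{MM}). So some $x\in\{\kappa,\kappa+\sigma^2\}$ lifts to $B\Top$, and $x\nu=\kappa\nu$.

Put $k=d-15\geq15$. The maps $BO(k)\to BO$ and $\Gamma_k\to\Top/O$ are at least $k$-connected, and hence so is $B\Top(k)\to B\Top$. Thus $x$ is the reduced class of an $\R^k$-bundle $\zeta$ over $S^{15}$. Let $M$ be the fiberwise one-point compactification of $\zeta$. It is a closed $14$-connected $d$-manifold, so $\ks(M)=0$ and $M$ has a PL structure \cite{KS}.

Along the zero section, $\tau M$ is stably $\zeta$. Fixing $n-2$ further points off the zero section gives a map $S^{15}\to C_{n-1}(M)$, under which $\xi$ pulls back to $d+x$. By Lemma~\ref{L:theta}, the component of $(d+x)\times\Theta$ in the summand
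\[
\wt\Sph\big(S^{15}\wedge(S^2\cup_2e^3)\big)\subset\Sph(S^{15}\times R)
\]
is the image of $x\cdot\nu\in\pi_{18}(BG)$, under a map whose kernel is $2\pi_{18}(BG)$.

Under $\pi_{18}(BG)=\pi^s_{17}$, the element $x\cdot\nu$ is the usual product $x\nu$. Indeed, both are obtained by composing $x\colon S^{14}\to SG\simeq Q_0S^0$ with a map $S^{17}\to S^{14}$ representing $\nu$. Since $2\pi^s_{17}=0$ and $x\nu\neq0$, we conclude that $\xi\times\Theta\neq0$. By Proposition~\ref{P:brauer}, the transposition extends to no completion of $C_n(M)$.
\end{proof}

\end{document}
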